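\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}{\smallbreak\noindent{\bf Proof.~}}
  {\unskip\nobreak\hfill\hskip 2em$\square$\par\medbreak}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\core}{core}
\def\cP{\mathcal{P}}
\def\cO{\mathcal{O}}
\def\eps{\varepsilon}
\def\la{\lambda}

\title{On bi-reversible automata\\defining finite transformation groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\maketitle

\begin{abstract}
We prove that it is decidable whether a bi-reversible automaton defines a
finite group, and whether a cocompact lattice in a product of two trees is
irreducible.  The latter result solves a problem of Wise.  Both algorithms
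rest on a bound for the orders of the finite groups that can occur.  The
bound is a tower of exponentials, and a series of examples shows that for
automata the height of the tower is optimal up to a constant factor.
\end{abstract}

\section{Introduction}\label{main}

Each state of an invertible Mealy automaton $A$ acts as a permutation on the
words over the alphabet of $A$.  These permutations generate a group $G(A)$,
called the group defined by $A$.  Very small automata can define
complicated groups, and the structure of $G(A)$ is hard to read off from the
transition table.  The first thing one wants to know is whether $G(A)$ is
finite.  Grigorchuk, Nekrashevych, and Sushchanskii \cite{GNS} asked if an
algorithm can decide this.

We study this question for bi-reversible automata, which were introduced in
\cite{MNS}.  They are the main source of automata defining free groups.  The
first such examples were found by Glasner and Mozes \cite{GM}.  M.~Vorobets
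and Y.~Vorobets \cite{VV} obtained a series over the binary alphabet that
begins with the two automata of Aleshin.  Their method is to study an
automaton together with its dual, in which states and letters exchange
roles.  The two groups arising in this way are both finite or both infinite,
but no general procedure was known that tells which is the case.  Tests that
settle many examples were developed in \cite{AKLMP}, and Klimann \cite{K}
gave an algorithm for invertible reversible automata with two states or two
letters.  For semigroups defined by arbitrary automata, finiteness is
undecidable by a theorem of Gillibert \cite{Gi}.

\begin{theorem}\label{main1}
There is an algorithm that, given a bi-reversible automaton $A$, decides
whether the group $G(A)$ is finite.  The same holds for all invertible
reversible automata.
\end{theorem}

The word problem in $G(A)$ is solvable, so finiteness can always be
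confirmed by listing elements.  The difficulty is to know when to give up.
Let $\exp_0(t)=t$ and $\exp_{h+1}(t)=2^{\exp_h(t)}$.

\begin{theorem}\label{main2}
There is an effective absolute constant $c$ with the following property.  If
a bi-reversible automaton $A$ with $m$ states over an $n$-letter alphabet
defines a finite group, then
$$
|G(A)|\le\exp_{c\min(m,n)}(m+n).
$$
\end{theorem}

For a fixed alphabet this is an elementary function of the number of states.
In general a tower of linear height cannot be avoided.

\begin{theorem}\label{main3}
For any $n\ge1$ there is a bi-reversible automaton with $5n$ states over a
$5n$-letter alphabet that defines a finite group of order at least
$\exp_{2n-1}(1)$.
\end{theorem}

The finiteness problem has a geometric counterpart.  Let $Y_1$ and $Y_2$ be
connected, locally finite graphs without loops or multiple edges.  A
subgroup $\Gamma$ of $\Aut(Y_1)\times\Aut(Y_2)$ is a {\em cocompact
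lattice\/} if it acts on the vertices of $Y_1\times Y_2$ with finitely many
orbits and finite stabilizers.  Put $\Gamma_j=\Gamma\cap\Aut(Y_j)$.  The
lattice is {\em reducible\/} if $\Gamma_1\times\Gamma_2$ has finite index in
$\Gamma$, and {\em irreducible\/} otherwise.  By \cite{GM}, a bi-reversible
automaton gives rise to a cocompact lattice in a product of two trees.  This
lattice is reducible exactly when the automaton defines a finite group.

Irreducible lattices in products of two trees include the non-residually
finite groups of Wise \cite{W} and the simple groups of Burger and Mozes
\cite{BM}.  Wise asked whether irreducibility can be recognized by an
algorithm (see \cite{W}, \cite[Section 4]{C1}, and the introduction of
\cite{C2}).  There are useful criteria under primitivity or double
transitivity assumptions on the local actions \cite{BM}, \cite{C2}.  Another
sufficient condition for irreducibility was recently found by Caprace and
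Vast \cite{CV}.  The following two theorems need no assumption on the local
actions.  We say that $\Gamma$ has {\em size at most\/} $n$, where $n\ge2$,
if $n$ bounds the degrees of $Y_1$ and $Y_2$, the number of $\Gamma$-orbits
of vertices of $Y_1\times Y_2$, and the orders of the stabilizers of these
vertices.

\begin{theorem}\label{main4}
There is an effective absolute constant $c$ such that every reducible
cocompact lattice $\Gamma$ of size at most $n$ satisfies
$$
[\Gamma:\Gamma_1\times\Gamma_2]\le\exp_{cn^4}(n).
$$
\end{theorem}

\begin{theorem}\label{main5}
Irreducibility of a cocompact lattice in a product of two trees is
decidable.  In particular, given a finite connected square complex whose
universal cover is a product of two trees, one can decide whether it has a
finite cover that is a product of two graphs.
\end{theorem}

Let us outline the proof of Theorem \ref{main2}.  If $G(A)$ is finite, then
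the groups $G_1$ and $G_2$ defined by $A$ and by its dual fit into a finite
group $\Delta=G_1G_2$.  Conjugation by a generator of $\Delta$ changes each
$G_j$ only up to bounded index.  We descend a chief series of $\Delta$ and
record how far the image of $G_1$ is from being normal.  The length of the
series is unknown, but the recorded quantity changes at a bounded number of
steps.  This observation is a finite form of an argument of Caprace,
Kropholler, Reid, and Wesolek \cite{CKRW}.  Using the degree of a coset
graph to control a normal series is likewise an established idea in the
theory of locally compact groups (see \cite{RW}).  The new part is the
estimate of the change at a single step.  For an Abelian chief factor it
comes from Clifford's theorem.  For a non-Abelian chief factor we need both
$G_1$ and $G_2$, as well as an inequality for subgroups of a direct power
that is proved by averaging over all orderings of the coordinates.  The
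classification of finite simple groups is used once, to bound the order of a
simple group in terms of its largest prime divisor.

Our algorithms are far from practical.  We do not know whether either
problem can be solved in elementary time.

Section \ref{auto} contains the necessary facts about automata.  Sections
\ref{core} and \ref{chief} deal with finite groups and lead to the main
estimate, Theorem \ref{chief5}.  In Section \ref{fin} we deduce from it
Theorem \ref{main2} (Theorem \ref{fin1}) and Theorem \ref{main1} (Corollary
\ref{fin2}).  Section \ref{lat} treats lattices and gives Theorems
\ref{main4} and \ref{main5} (Theorems \ref{lat3} and \ref{lat4}).  The
examples for Theorem \ref{main3} (Theorem \ref{series3}) are constructed in
Section \ref{series}.

\section{Automata}\label{auto}

All automata in this paper are finite.  Thus an {\em automaton\/}
$A=(Q,X,\phi,\psi)$ consists of a finite nonempty set $Q$ of states, a
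finite nonempty alphabet $X$, and maps $\phi:Q\times X\to Q$ and
$\psi:Q\times X\to X$.  Let $X^*$ be the set of words over $X$.  The
transformations $A_q:X^*\to X^*$, $q\in Q$, fix the empty word and satisfy
$$
A_q(xw)=\psi(q,x)\,A_{\phi(q,x)}(w),\qquad x\in X,\ w\in X^*.
$$
The automaton is {\em invertible\/} if all maps $\psi(q,\cdot)$ are
permutations of $X$.  Then the $A_q$ are permutations of $X^*$, and $G(A)$
is the group they generate.  The automaton is {\em reversible\/} if all maps
$\phi(\cdot,x)$ are permutations of $Q$.  It is {\em bi-reversible\/} if it
is invertible and reversible, and $(\phi,\psi)$ is a permutation of
$Q\times X$.

The {\em dual\/} $D$ of $A$ has state set $X$ and alphabet $Q$.  On reading
$q$ in the state $x$, it writes $\phi(q,x)$ and moves to the state
$\psi(q,x)$.  The dual of a bi-reversible automaton is bi-reversible.

\begin{lemma}[\cite{N}, \cite{AKLMP}]\label{auto1}
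Let $A$ be an invertible reversible automaton with dual $D$.

(i) The group $G(A)$ is finite if and only if $G(D)$ is finite.

(ii) If $A$ is not bi-reversible, then $G(A)$ is infinite.
\end{lemma}

To a bi-reversible automaton $A$ one associates the group
$$
\Gamma(A)=\langle\,Q\sqcup X\mid qx=\psi(q,x)\phi(q,x)
\mbox{ for all }q\in Q,\ x\in X\,\rangle.
$$
Denote by $F_Q$ and $F_X$ its subgroups generated by $Q$ and $X$.

\begin{proposition}[\cite{GM}; see also \cite{BK}]\label{auto2}
The groups $F_Q$ and $F_X$ are free with bases $Q$ and $X$.  Moreover,
$F_Q\cap F_X=1$ and $\Gamma(A)=F_QF_X=F_XF_Q$.  The universal cover of the
presentation complex of $\Gamma(A)$ is a product of two trees, and $F_Q$,
$F_X$ are the stabilizers of vertices in the two factors.
\end{proposition}

Reading words backwards gives an anti-isomorphism $\Gamma(A)\to\Gamma(D)$
that preserves $F_Q$ and $F_X$.  We use it to transfer statements about
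$F_Q$ to $F_X$.

The {\em core\/} of a subgroup is the intersection of its conjugates, that
is, the largest normal subgroup of the ambient group contained in it.  Let
$K_Q$ and $K_X$ be the cores of $F_Q$ and $F_X$ in $\Gamma(A)$.  The next
lemma is known, and we include its short proof.

\begin{lemma}[\cite{BK}]\label{auto3}
The group $F_Q$ permutes the cosets $wF_Q$, $w\in X^*$, by the rule
$q\cdot wF_Q=A_q(w)F_Q$.  The kernel of this action is $K_Q$.  Hence
$F_Q/K_Q\cong G(A)$, and similarly $F_X/K_X\cong G(D)$.
\end{lemma}

\begin{proof}
The cosets are distinct by Proposition \ref{auto2}, and the rule follows
from the defining relations.  The kernel $K$ of the action contains $K_Q$
and is normal in $F_Q$.  It remains to show that every $x\in X$ normalizes
$K$.

Since $A$ is invertible, any product $qy$ with $q\in Q^{\pm1}$, $y\in X$ can
be rewritten as $y'q'$ with $y'\in X$, $q'\in Q^{\pm1}$.  So for $k\in K$ we
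have $kx=x'k'$, where $x'\in X$ and $k'\in F_Q$ is not longer than $k$.  As
$k$ fixes all cosets $xwF_Q$, we get $x'=x$ and $k'\in K$.  Thus conjugation
by $x$ maps the finite set of elements of $K$ of length at most $r$
injectively into itself, for each $r$.  Therefore $x^{-1}Kx=K$.
\end{proof}

\section{Cores of subgroups}\label{core}

In this section and the next one all groups are finite.  Logarithms are to
base $2$.  For quantities $a,b\ge1$ we write $a\preceq b$ if
$a\le\exp_c(b)$ for an absolute constant $c$.  Every such constant can be
computed from the proofs.  Sums, products, powers, and factorials of
quantities that are $\preceq b$ are again $\preceq b$, and the relation is
transitive.  We apply these rules only an absolutely bounded number of
times, except in the proof of Theorem \ref{chief5}, where the applications
are counted.

\begin{lemma}\label{core1}
Suppose a group $H$ is generated by $d$ elements.

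(i) A subgroup of index $a$ in $H$ is generated by at most $ad$ elements.

(ii) The intersection of all subgroups of index at most $a$ in $H$ is a
characteristic subgroup of index $\preceq a+d$.
\end{lemma}

\begin{proof}
Part (i) is Schreier's lemma.  For (ii), note that there are at most
$(a!)^d$ homomorphisms $H\to\Sym(a)$, and each of the subgroups contains the
kernel of one of them.
\end{proof}

Fix an integer $M\ge2$ and a group $\Delta$ with a generating set $S$ such
that $|S|\le M$.  For a subgroup $G\le\Delta$ and $\delta\in\Delta$ let
$$
b(G)=[G:\core(G)],\qquad i_\delta(G)=[G:G\cap\delta G\delta^{-1}].
$$
Cores are always taken in $\Delta$.  The number $i_\delta(G)$ is the size of
the $G$-orbit of the coset $\delta G$.  It equals $1$ for $\delta\in G$, and
\begin{equation}\label{eq1}
i_{\delta^{-1}}(G)=i_\delta(G),\qquad
i_{\gamma\delta}(G)\le i_\gamma(G)\,i_\delta(G).
\end{equation}
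We call $G$ an {\em $M$-tame\/} subgroup if it is generated by at most $M$
elements and $i_s(G)\le M$ for all $s\in S$.

Let $N$ be a normal subgroup of $\Delta$.  The numbers $b(GN)$ and $i_s(GN)$
coincide with the corresponding numbers for the image of $G$ in $\Delta/N$.
Also, $i_s(GN)$ is the size of the $G$-orbit of $sGN$, so it divides
$i_s(G)$.  In particular, the image of an $M$-tame subgroup is $M$-tame.  We
shall often use the subgroups
\begin{equation}\label{eq2}
K=\core(GN),\qquad C=G\cap K.
\end{equation}
Since $N\le K\le GN$, we have $K=CN$ and $[G:C]=b(GN)$.  If $G$ is $M$-tame,
then $C$ is generated by at most $Mb(GN)$ elements.

The next three lemmas estimate $b(G)$ in terms of $b(GN)$.

\begin{lemma}[cf.\ \cite{CKRW}]\label{core2}
If $i_s(GN)=i_s(G)$ for all $s\in S$, then $b(G)=b(GN)$.
\end{lemma}

\begin{proof}
By assumption the cosets $sG$ and $sGN$ have the same stabilizer in $G$.
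The group $C$ fixes $sGN$, so it fixes $sG$.  Thus $s^{-1}Cs\le G\cap K=C$
for all $s\in S$, and $C$ is normal in $\Delta$.  Since $\core(G)\le G\cap
K$, we conclude that $C=\core(G)$.
\end{proof}

\begin{lemma}\label{core3}
Suppose $G$ is $M$-tame and $N$ is an Abelian minimal normal subgroup of
$\Delta$, of exponent $p$.  Then $b(G)\preceq M+p+b(GN)$.
\end{lemma}

\begin{proof}
By Lemma \ref{core2} we may assume that $gsGN=sGN$ but $gsG\ne sG$ for some
$g\in G$ and $s\in S$.  Then $s^{-1}gsG=vG$ for some $v\in N\setminus G$.
By (\ref{eq1}), the $G$-orbit of this coset has at most $M^2$ elements.  The
$G$-set $GN/G$ is isomorphic to $N/(G\cap N)$, with $G$ acting by
conjugation.  So the $C$-orbit of the image of $v$ spans a nonzero submodule
of $N/(G\cap N)$ on which $C$ induces a group of order at most $(M^2)!$.

The groups $C$ and $K=CN$ induce the same automorphisms of $N$.  Hence the
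$K$-module $N$ has a composition factor on which $K$ induces a group of
order at most $(M^2)!$.  Now $N$ is a simple $\Delta$-module and $K$ is
normal in $\Delta$.  By Clifford's theorem, $N$ is a direct sum of simple
$K$-modules that are conjugate under $\Delta$.  Therefore $C$ induces a
group of order at most $(M^2)!$ on every summand.  By Lemma \ref{core1}, the
centralizer $C_0$ of $N$ in $C$ has index $\preceq M+b(GN)$ in $G$, and it
is generated by $d\preceq M+b(GN)$ elements.

The centralizer of $N$ in $K$ is $K_0=C_0N$, and it is normal in $\Delta$.
Let $R$ be the subgroup generated by all commutators and $p$-th powers in
$K_0$.  Then $R$ is normal in $\Delta$ as well.  Since $N$ is central in
$K_0$ and has exponent $p$, the group $R$ is generated by the commutators
and $p$-th powers in $C_0$.  Thus $R\le\core(G)$ and $[C_0:R]\le p^d$.
\end{proof}

\begin{lemma}\label{core4}
Suppose $G$ is $M$-tame and $N$ is any normal subgroup of $\Delta$.  Then
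$b(G)\preceq M+|G\cap N|+b(GN)$.
\end{lemma}

\begin{proof}
Put $u=|G\cap N|$.  Let $G^{(r)}$ be the intersection of the groups $\delta
G\delta^{-1}$, where $\delta$ runs over products of at most $r$ elements of
$S$.  Then $G^{(0)}=G$ and $s^{-1}G^{(r+1)}s\le G^{(r)}$ for $s\in S$.  By
(\ref{eq1}) and Lemma \ref{core1}, $[G:G^{(u)}]\preceq M+u$.

The image of $C\cap G^{(u)}$ in $K/N$ has index at most $[G:G^{(u)}]$, and
$K/N$ is a quotient of $C$.  By Lemma \ref{core1}, this image contains a
characteristic subgroup $K_0/N$ of $K/N$ of index $\preceq M+u+b(GN)$.  So
$K_0$ is normal in $\Delta$ and $N\le K_0\le G^{(u)}N$.

Let $J_r=K_0\cap G^{(r)}$.  We have $K_0=J_uN$, whence $J_0=J_u(G\cap N)$
and $[J_0:J_u]\le u<2^u$.  It follows that $J_r=J_{r+1}$ for some $r<u$.
Then $s^{-1}J_rs\le J_r$ for all $s\in S$, so $J_r\le\core(G)$.  Finally,
$$
[G:J_r]\le u\,[G:J_0]=u\,[GN:K_0]=u\,b(GN)\,[K:K_0],
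$$
which gives the required estimate.
\end{proof}

\section{Chief factors}\label{chief}

In view of Lemma \ref{core4}, our task is to bound the intersection of a
tame subgroup with a non-Abelian chief factor.

Let $V=T_1\times\dots\times T_m$ be a direct product of copies of a
non-Abelian simple group $T$, and let $t=|\Aut(T)|$.  We identify $V$ with
its group of inner automorphisms.  The group $\Aut(V)$ permutes the factors
$T_i$, and so acts on the set $\Omega=\{1,\dots,m\}$.  The kernel of this
action is $E=E_1\times\dots\times E_m$, where $E_i=\Aut(T_i)$.  We call a
subgroup of $E$ {\em full\/} if its projection to $E_i$ contains $T_i$ for
every $i$.

\begin{lemma}\label{chief1}
Suppose a group $\Theta\le\Aut(V)$ contains $V$, is transitive on $\Omega$,
and is generated by a set $S'$.  Let $U\le E$ be a subgroup that is not
full.  Assume that for each $s\in S'$

(i) $[U:U\cap sUs^{-1}]\le a$;

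(ii) there is a subgroup $\Theta_s\le\Theta$ that normalizes both $U$ and
$sUs^{-1}$, and whose orbits on $\Omega$ all have size at least $\la$.

\noindent Then $\la\log|U|\le4|S'|\,t\,2^t\,m\log a$.
\end{lemma}

\begin{proof}
We may assume that $U\ne1$.  Given a linear order $<$ on $\Omega$ and a
subgroup $H\le E$, let $H_i^<$ be the projection to $E_i$ of the group of
those elements of $H$ whose coordinates $j<i$ are trivial.  Then
$|H|=\prod_i|H_i^<|$.  If $J\le H$, then $J_i^<\le H_i^<$ for all $i$.  By
the product formula, at most $\log[H:J]$ of these inclusions are strict.

Let $\cP$ be the set of all nontrivial subgroups of the groups
$E_1,\dots,E_m$.  It has at most $m2^t$ elements, and $\Theta$ acts on it by
conjugation.  For $P\in\cP$ with $P\le E_i$, denote by $\mu_H(P)$ the
proportion of linear orders such that $H_i^<=P$.  Since all orders are
counted, we have
$$
\mu_{gHg^{-1}}(gPg^{-1})=\mu_H(P),\qquad g\in\Theta.
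$$
The group $U\cap sUs^{-1}$ has index at most $a$ in both $U$ and $sUs^{-1}$.
So for any fixed order the groups $U_i^<$ and $(sUs^{-1})_i^<$ differ for at
most $2\log a$ values of $i$.  Averaging over the orders, we obtain
\begin{equation}\label{eq3}
\sum_{P\in\cP}|\mu_U(P)-\mu_{sUs^{-1}}(P)|\le4\log a,\qquad s\in S'.
\end{equation}
The product formula gives $\sum_P\mu_U(P)\log|P|=\log|U|$.  Hence some
$P_0\in\cP$ satisfies $\mu_U(P_0)\ge\eps$, where $\eps=\log|U|/(mt2^t)$.

Let $\cO$ be the $\Theta$-orbit of $P_0$.  We claim that $\mu_U$ vanishes
somewhere on $\cO$.  Suppose not, and take any $i\in\Omega$.  The orbit
contains a subgroup $P\le E_i$ along with all its $T_i$-conjugates.  All of
them lie in the projection of $U$ to $E_i$.  So this projection contains
$[P,T_i]$, which is a nontrivial normal subgroup of $T_i$ and therefore
equals $T_i$.  Thus $U$ is full, a contradiction.

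It follows that for $0<\theta<\eps$ the set
$Z_\theta=\{P\in\cO\mid\mu_U(P)>\theta\}$ is a nonempty proper subset of
$\cO$.  So for some $s\in S'$ it differs from its translate
$$
s\cdot Z_\theta=\{P\in\cO\mid\mu_{sUs^{-1}}(P)>\theta\}.
$$
The symmetric difference of these two sets is $\Theta_s$-invariant, hence it
has at least $\la$ elements.  Integrating over $\theta$, as in the usual
co-area argument, and using (\ref{eq3}), we get
$$
\eps\la\le\sum_{s\in S'}\int_0^\eps
|Z_\theta\mathbin{\triangle}s\cdot Z_\theta|\,d\theta\le4|S'|\log a.
$$
This is the required inequality.
\end{proof}

We return to the group $\Delta=\langle S\rangle$.  Suppose $V=N/N'$ is a
non-Abelian chief factor of $\Delta$, and let $\rho:\Delta\to\Aut(V)$ be the
action by conjugation.  Then $\rho(\Delta)$ contains $V$ and is transitive
on $\Omega$.  For $G\le\Delta$ let $u(G)=|\rho(G)\cap E|$, and let $\la(G)$
be the smallest size of a $G$-orbit on $\Omega$.

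\begin{lemma}\label{chief2}
Suppose $G$ is $M$-tame and has a subgroup $L$ of index at most $M$ with
$\core(L)=1$.  Then $\la(G)\log u(G)\le M_1m$ for some $M_1\preceq M+|T|$.
\end{lemma}

\begin{proof}
Let $G_0$ be the largest normal subgroup of $G$ contained in $L$ and in all
groups $sGs^{-1}$ and $s^{-1}Gs$, $s\in S$.  By Lemma \ref{core1}, the index
$a=[G:G_0]$ satisfies $a\preceq M$.  Put $B=\rho^{-1}(E)$ and $W=G_0\cap B$.
For each $s\in S$, both $W$ and $sWs^{-1}$ are normal subgroups of $G\cap
sGs^{-1}$.

Call a subgroup of $B$ full if its image under $\rho$ is full.  This
property is invariant under conjugation in $\Delta$.  We shall prove that
$W$ is not full.  Since the $T_i$ are perfect, the mutual commutator of two
full subgroups is full.  Hence any full subgroup $H$ has a unique smallest
full normal subgroup $R(H)$.  If $J$ is a full normal subgroup of $H$, then
$R(J)=R(H)$.  Indeed, $R(H)$ is a full normal subgroup of $J$, while $R(J)$
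is normal in $H$ by its uniqueness.

Assume that $W$ is full.  Applying the last remark to $H=B\cap G\cap
sGs^{-1}$, we obtain
$$
R(W)=R(H)=R(sWs^{-1})=sR(W)s^{-1}.
$$
So $R(W)$ is a nontrivial normal subgroup of $\Delta$ contained in $L$,
which is impossible.

Now we apply Lemma \ref{chief1} to $\Theta=\rho(\Delta)$, $S'=\rho(S)$, and
$U=\rho(W)$.  The group $W$ lies in $sGs^{-1}$, where $sG_0s^{-1}$ has index
$a$.  Hence $[W:W\cap sWs^{-1}]\le a$, which implies condition (i).
Condition (ii) holds for the group $\rho(G\cap sGs^{-1})$ with
$\la=\la(G)/M$.  Since $u(G)\le a|U|$ and $\la(G)\le m$, we conclude that
$\la(G)\log u(G)\le(4M^2t2^t+1)\,m\log a$.
\end{proof}

Lemma \ref{chief2} is useful when $G$ has long orbits or when $u(G)$ is
exponential in $m$.  A second subgroup will allow us to reduce to these
cases.  We say that subgroups $G_1,G_2$ of $\Delta$ form an {\em $M$-pair\/}
if

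(a) both of them are $M$-tame;

(b) each $G_j$ has a subgroup $L_j$ of index at most $M$ with
$\core(L_j)=1$;

(c) there are at most $M$ double cosets $G_1\delta G_2$, and
$|G_1\cap\delta G_2\delta^{-1}|\le M$ for all $\delta\in\Delta$.

\noindent Below $|H|_p$ denotes the order of a Sylow $p$-subgroup of $H$.

\begin{lemma}\label{chief3}
Suppose $G_1,G_2$ form an $M$-pair in $\Delta$.

(i) Every composition factor $T$ of $\Delta$ satisfies $|T|\preceq M$.

(ii) There is $M_2\preceq M$ such that
$|\rho(\Delta)|_p\le M_2\,|\rho(G_1)|_p\,|\rho(G_2)|_p$ for every
homomorphism $\rho$ defined on $\Delta$ and every prime $p$.
\end{lemma}

\begin{proof}
Let $p>M$ be a prime, and let $O$ be the subgroup generated by the
$p$-elements of $G_j$.  It lies in every subgroup of $G_j$ of index at most
$M$.  So $s^{-1}Os\le G_j$, and hence $s^{-1}Os\le O$, for all $s\in S$.
Also $O\le L_j$, and therefore $O=1$.  Thus no prime greater than $M$
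divides $|G_1||G_2|$.  Adding up the sizes of the double cosets, we find
that
\begin{equation}\label{eq4}
M!\,|\Delta|=z\,|G_1||G_2|
\end{equation}
for a positive integer $z\le k$, where $k=M\cdot M!$.  So all prime divisors
of $|\Delta|$ are at most $k$.

Now (i) follows from the classification of finite simple groups by a
well-known argument.  Cyclic groups, sporadic groups, and the Tits group
cause no difficulty.  If $T$ is alternating, its degree is less than $2k$ by
Bertrand's postulate.  Let $T$ be of Lie type in characteristic $p$, so that
$p\le k$.  The order formulas provide an integer $e\ge1$ such that every
prime divisor of $p^e-1$ divides $|T|$ and $|T|\le p^{248e^2}$.  (If $q$ is
the field parameter, take $p^e=q$ for an exceptional group.  For a classical
group take the largest factor of the form $q^j-1$ in the formula.)  If
$e>6$, then by Zsigmondy's theorem \cite{Z} there is a prime modulo which
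$p$ has order $e$.  This prime exceeds $e$ and divides $|T|$.  Hence
$e\le\max(6,k)$ and $|T|\preceq M$.

To prove (ii), choose a Sylow $p$-subgroup $P$ of $\Delta$ that contains a
Sylow $p$-subgroup $P_1$ of $G_1$ and a Sylow $p$-subgroup $P_2$ of a
conjugate of $G_2$.  By (c) and (\ref{eq4}),
$|P_1P_2|\ge|P_1||P_2|/M\ge|P|/(kM)$.  The fibers of $\rho$ on $P$ are of
equal size, so $|\rho(P_1)||\rho(P_2)|\ge|\rho(P_1P_2)|\ge|\rho(P)|/(kM)$.
We can take $M_2=kM$.
\end{proof}

\begin{proposition}\label{chief4}
Suppose $G_1,G_2$ form an $M$-pair in $\Delta$, and $V=N/N'$ is a
non-Abelian chief factor of $\Delta$.  Then $u(G_1)\preceq M+b(G_1N)$.
\end{proposition}

\begin{proof}
By Lemma \ref{chief3}, $t\preceq M$.  So Lemma \ref{chief2} holds for both
$G_1$ and $G_2$ with some $M_1\preceq M$.

Choose an odd prime $p$ dividing $|T|$.  Let $f$ be the order of a Sylow
$p$-subgroup of the permutation group induced by $\Delta$ on $\Omega$.  As
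$f$ divides $m!$, we have $f\le p^{m/(p-1)}\le p^{m/2}$.  Further,
$|\rho(\Delta)|_p\ge p^mf$ and $|\rho(G_j)|_p\le u(G_j)f$.  Lemma
\ref{chief3} now yields
$$
3^{m/2}\le p^m/f\le M_2\,u(G_1)\,u(G_2).
$$
If $(3/2)^{m/2}\le M_2$, then $u(G_1)\le t^m\preceq M$ and we are done.
Otherwise $\log u(G_j)\ge m/4$ for some $j\in\{1,2\}$.  For this $j$, Lemma
\ref{chief2} gives $\la(G_j)\le4M_1$.

Put $b=b(G_1N)$ and define $K$ and $C$ by (\ref{eq2}) with $G=G_1$.  Since
$K$ is normal in $\Delta$, all its orbits on $\Omega$ have the same size
$\kappa$.  They are also the orbits of $C$, because $K=CN$ and $N$ acts
trivially on $\Omega$.  Hence the size of any $G_1$-orbit is between
$\kappa$ and $b\kappa$.

Suppose $j=1$.  Then $\kappa\le4M_1$.  The group $\rho(C)$ embeds into a
direct power of $\Aut(T^\kappa)$, and $|\Aut(T^\kappa)|=t^\kappa\kappa!
\preceq M$.  Since $C$ is generated by at most $Mb$ elements, Lemma
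\ref{core1} implies that $|\rho(C)|\preceq M+b$.  So
$u(G_1)\le b\,|\rho(C)|\preceq M+b$.

Suppose $j=2$.  Let $\Omega_0$ be a $G_2$-orbit of size at most $4M_1$.  The
sets $G_1\delta\Omega_0$ cover $\Omega$ as $\delta$ runs over
representatives of the double cosets $G_1\delta G_2$.  So $G_1$ has at most
$4MM_1$ orbits on $\Omega$, and $m\le4MM_1b\kappa\le4MM_1b\,\la(G_1)$.  Now
Lemma \ref{chief2}, applied to $G_1$, gives $\log u(G_1)\le4MM_1^2b$.
\end{proof}

\begin{theorem}\label{chief5}
Suppose $G_1,G_2$ form an $M$-pair in a finite group $\Delta$, and
$\prod_{s\in S}i_s(G_1)\le2^\ell$ for an integer $\ell\ge1$.  Then
$|\Delta|\le\exp_{c\ell}(M)$, where $c$ is an effective absolute constant.
\end{theorem}

\begin{proof}
Take a chief series $\Delta=N_0>N_1>\dots>N_r=1$ and put
$$
b_k=b(G_1N_k),\qquad w_k=\prod_{s\in S}i_s(G_1N_k).
$$
Then $b_0=w_0=1$ and $w_r\le2^\ell$.  Each factor of $w_k$ divides the
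corresponding factor of $w_{k+1}$.  So $w_{k+1}\ne w_k$ for at most $\ell$
values of $k$.

We apply the lemmas of Section \ref{core} to the group $\Delta/N_{k+1}$, its
minimal normal subgroup $V=N_k/N_{k+1}$, and the image $\overline G$ of
$G_1$.  If $w_{k+1}=w_k$, then $b_{k+1}=b_k$ by Lemma \ref{core2}.  In any
case $b_{k+1}\preceq M+b_k$.  For Abelian $V$ this follows from Lemmas
\ref{core3} and \ref{chief3}.  For non-Abelian $V$ it follows from Lemma
\ref{core4} and Proposition \ref{chief4}, since $\overline G\cap V$ embeds
into $\rho(G_1)\cap E$.  Thus the quantity $M+b_k$ changes at most $\ell$
times, and each time $M+b_{k+1}\le\exp_{c_0}(M+b_k)$ for an absolute
constant $c_0$.  Hence
$$
M+b(G_1)\le\exp_{c_0\ell}(M+1).
$$

The group $C=\core(G_1)$ is generated by at most $Mb(G_1)$ elements.  The
$\Delta$-conjugates of $C\cap L_1$ have index at most $M$ in $C$, and their
intersection is trivial.  By Lemma \ref{core1},
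$|G_1|=b(G_1)|C|\preceq M+b(G_1)$.  Finally, $\Delta$ acts faithfully on the
cosets of $L_2$, and $[\Delta:L_2]\le M^2|G_1|$ by (b) and (c).  Therefore
$|\Delta|\preceq M+b(G_1)$.
\end{proof}

\section{The finiteness problem}\label{fin}

\begin{theorem}\label{fin1}
Let $A$ be a bi-reversible automaton with $m$ states over an $n$-letter
alphabet, and let $D$ be its dual.  If $G(A)$ is finite, then
$$
|G(A)|\,|G(D)|\le\exp_{c\min(m,n)}(m+n),
$$
where $c$ is an effective absolute constant.
\end{theorem}

\begin{proof}
By Lemma \ref{auto1}, $G(D)$ is finite too.  Interchanging $A$ and $D$ if
necessary, we assume that $n\le m$.  In the notation of Section \ref{auto},
let $\Delta=\Gamma(A)/K_QK_X$, and let $G_1$ and $G_2$ be the images of
$F_Q$ and $F_X$ in $\Delta$.  Since $F_Q\cap F_X=1$, the kernels of the maps
$F_Q\to G_1$ and $F_X\to G_2$ are $K_Q$ and $K_X$, and $G_1\cap G_2=1$.
Also $\Delta=G_1G_2$.  By Lemma \ref{auto3}, $\Delta$ is a finite group of
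order $|G(A)||G(D)|$.

Let $S$ be the image in $\Delta$ of the union of $Q$ and a set of
representatives of the $G(A)$-orbits on $X$.  Letters from the same orbit
lie in the same double coset of $F_Q$, so $S$ generates $\Delta$.  We check
that $G_1,G_2$ form an $M$-pair for $M=(m+n)!$.

If $s$ is the image of a state, then $i_s(G_1)=1$.  If $s$ is the image of a
letter, then $i_s(G_1)$ is at most the size of the orbit of this letter.
So $G_1$ is $M$-tame and $\prod_{s\in S}i_s(G_1)\le2^n$.  By symmetry and
(\ref{eq1}), $i_s(G_2)\le m$ for all $s\in S$.  This proves (a).  There is
just one double coset $G_1\delta G_2$, and its size is $|G_1||G_2|$.  This
proves (c).

To prove (b), let $L\le F_Q$ be the subgroup fixing all cosets $xF_Q$, $x\in
X$.  It contains $K_Q$, and its image $L_1$ has index at most $n!$ in $G_1$.
Let $R$ be the preimage of $\core(L_1)$ in $F_Q$, so that $R\le L$.  For
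$g\in R$ and $x\in X$, the element $x^{-1}gx$ belongs to $F_Q$ and maps into
$\core(L_1)$.  Hence it belongs to $R$.  By induction $w^{-1}gw\in F_Q$ for
all $w\in X^*$, and so $g\in K_Q$ by Lemma \ref{auto3}.  Thus
$\core(L_1)=1$.  The subgroup $L_2$ is obtained symmetrically.

It remains to apply Theorem \ref{chief5} with $\ell=n$.
\end{proof}

\begin{corollary}\label{fin2}
It is decidable whether an invertible reversible automaton defines a finite
group.
\end{corollary}

\begin{proof}
If the automaton $A$ is not bi-reversible, then $G(A)$ is infinite by Lemma
\ref{auto1}.  Otherwise we use the solution of the word problem \cite{GNS}
to compute the balls of radius $1,2,3,\dots$ in the Cayley graph of $G(A)$.
Eventually either two consecutive balls coincide, or the size of a ball
exceeds the bound of Theorem \ref{fin1}.  The group is finite in the first
case and infinite in the second.
\end{proof}

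\section{Lattices in products of graphs}\label{lat}

We begin with a standard fact about generators.

\begin{lemma}\label{lat1}
Suppose a group acts on a connected graph of degree at most $2n$, with at
most $n$ orbits of vertices and with vertex stabilizers of order at most
$n$.  Then for any vertex $v$ the group is generated by at most $3n^2$
elements, each of which moves $v$ by a distance of at most $2n$.
\end{lemma}

\begin{proof}
Choose a subtree that contains $v$ and has exactly one vertex in each orbit.
Take all elements that fix one of its vertices.  For each vertex $v'$
adjacent to the subtree, take also one element that sends a vertex of the
subtree to $v'$.  These elements satisfy the stated bounds.  By
connectedness, the translates of the subtree under the subgroup they
generate cover all vertices.  As this subgroup contains the stabilizer of
$v$, it is the whole group.
\end{proof}

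Let $\Gamma\le\Aut(Y_1)\times\Aut(Y_2)$ be a cocompact lattice of size at
most $n$.  Recall that $\Gamma_1$ is the kernel of its action on $Y_2$ and
$\Gamma_2$ is the kernel of its action on $Y_1$.  Fix a vertex $(y_1,y_2)$
of $Y_1\times Y_2$, and let $S$ be the generating set of $\Gamma$ given by
Lemma \ref{lat1}.  Let $H_1\ge\Gamma_1$ be the stabilizer of $y_2$ in
$\Gamma$, and let $H_2\ge\Gamma_2$ be the stabilizer of $y_1$.  The group
$H_j$ acts on $Y_j$ with at most $n$ orbits and with stabilizers of order at
most $n$.  So it is generated by at most $3n^2$ elements.  Denote by $G_j$
the image of $H_j$ in $\Delta=\Gamma/\Gamma_1\Gamma_2$.  The double cosets
$H_1\gamma H_2$ correspond to the $\Gamma$-orbits on $\Gamma y_1\times\Gamma
y_2$.  Hence there are at most $n$ double cosets $G_1\delta G_2$.

Let $H^{(r)}$ be the pointwise stabilizer in $\Gamma$ of the ball of radius
$2nr$ about $y_2$ in $Y_2$.  In particular, $H^{(0)}=H_1$.

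\begin{lemma}\label{lat2}
If $R$ is a normal subgroup of $\Gamma$ and $R\cap H^{(r)}=R\cap H^{(r+1)}$,
then $R\cap H^{(r)}\le\Gamma_1$.
\end{lemma}

\begin{proof}
We have $sH^{(r+1)}s^{-1}\le H^{(r)}$ for all $s\in S\cup S^{-1}$.  So the
group $R\cap H^{(r)}$ is normal in $\Gamma$.  It fixes pointwise the ball of
radius $2n$ about $y_2$, and the $\Gamma$-translates of this ball cover
$Y_2$.
\end{proof}

\begin{theorem}\label{lat3}
If $\Gamma$ is reducible, then $|\Delta|\le\exp_{cn^4}(n)$, where $c$ is an
effective absolute constant.
\end{theorem}

\begin{proof}
The group $\Delta$ is finite and is generated by the image of $S$.  We show
that $G_1,G_2$ form an $M$-pair for some $M\preceq n$.

For $s\in S$ the $H_1$-orbit of $sy_2$ lies in a sphere of radius at most
$2n$ about $y_2$.  So $i_s(G_1)\le n^{2n}$, and the same bound holds for
$G_2$.  This proves (a), and also shows that $\prod_si_s(G_1)\le2^{6n^4}$.

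The preimage of $G_1\cap\delta G_2\delta^{-1}$ in $\Gamma$ is
$$
H_1\Gamma_2\cap(\gamma H_2\gamma^{-1})\Gamma_1=
(H_1\cap\gamma H_2\gamma^{-1})\Gamma_1\Gamma_2,
$$
where $\gamma$ is a preimage of $\delta$.  The group $H_1\cap\gamma
H_2\gamma^{-1}$ is the stabilizer of $(\gamma y_1,y_2)$, so its order is at
most $n$.  This proves (c).

Let $L_1$ be the image of $H^{(n)}$ in $\Delta$.  Then $[G_1:L_1]\preceq n$.
Let $R$ be the preimage of $\core(L_1)$ in $\Gamma$.  Since $\Gamma_2\le
R\le H^{(n)}\Gamma_2$, we have
$$
R=(R\cap H^{(n)})\Gamma_2,\qquad
R\cap H^{(0)}=(R\cap H^{(n)})(\Gamma_2\cap H_1).
$$
The group $\Gamma_2\cap H_1$ fixes $(y_1,y_2)$, so its order is at most
$n<2^n$.  Hence $R\cap H^{(r)}=R\cap H^{(r+1)}$ for some $r<n$.  By Lemma
\ref{lat2}, $R\cap H^{(n)}\le\Gamma_1$.  Thus $R=\Gamma_1\Gamma_2$ and
$\core(L_1)=1$.  Together with the symmetric argument, this proves (b).

Now we apply Theorem \ref{chief5} with $\ell=6n^4$.
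\end{proof}

In the next theorem the lattice may be given in any form from which one can
compute a bound $n$ on its size and, for each $r$, the permutation group
$P_r=H_1/H^{(r)}$ induced by $H_1$ on the ball of radius $2nr$.  For a
product of trees, one such form is the finite quotient square complex or, if
the action is not free, the quotient complex of finite groups.  Indeed, from
it one constructs arbitrarily large balls in the product, generators of
$H_1$ as in Lemma \ref{lat1}, and their action on the balls.

\begin{theorem}\label{lat4}
It is decidable whether a cocompact lattice in $\Aut(Y_1)\times\Aut(Y_2)$ is
reducible.
\end{theorem}

\begin{proof}
We compute the nondecreasing sequence $|P_0|,|P_1|,\dots$ until either two
consecutive terms are equal or a term exceeds $n\exp_{cn^4}(n)$.

Suppose $|P_r|=|P_{r+1}|$.  By Lemma \ref{lat2} with $R=\Gamma$, the group
$\Gamma_1$ has finite index in $H_1$.  So it is finitely generated and has
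finitely many orbits on $Y_1$.  For each $k$, conjugation by $H_2$ permutes
the finite set of elements of $\Gamma_1$ that move $y_1$ by a distance of at
most $k$.  Hence a finite index subgroup of $H_2$ centralizes $\Gamma_1$ and
fixes a vertex in each $\Gamma_1$-orbit on $Y_1$.  This subgroup lies in
$\Gamma_2$.  Thus $G_1$ and $G_2$ are finite.  Then $\Delta$ is finite, being
a finite union of double cosets $G_1\delta G_2$.  So $\Gamma$ is reducible.

On the other hand, $|P_r|\le[H_1:\Gamma_1]=|G_1|\,|H_1\cap\Gamma_2|\le
n|\Delta|$ for all $r$.  So if some $|P_r|$ exceeds $n\exp_{cn^4}(n)$, then
$\Gamma$ is irreducible by Theorem \ref{lat3}.
\end{proof}

Consider a finite connected square complex whose universal cover is a
product of two trees.  The deck transformations that do not interchange the
factors form a cocompact lattice $\Gamma$, of index at most $2$ in the
fundamental group.  The complex is finitely covered by a product of two
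graphs if and only if $\Gamma$ is reducible, and then the smallest such
cover corresponds to $\Gamma_1\times\Gamma_2$.  This completes the proof of
Theorem \ref{main5}.

\section{Series of automata defining large finite groups}\label{series}

In this section $T=\Alt(5)$.  Fix five distinct elements $t_1,\dots,t_5\in
T$ with $t_1=(123)$ and $t_2=(12345)$.  They generate $T$.  Let
$Z_i=\{z_{i,1},\dots,z_{i,5}\}$, $i\ge1$, be disjoint five-element sets.

For $r\ge2$ we define an automaton $W^{(r)}$.  Its state set is the union of
the $Z_i$ with odd $i\le r$, and its alphabet is the union of the $Z_j$ with
even $j\le r$.  For a state $q=z_{i,a}$ and a letter $x=z_{j,b}$ we put
$$
(\phi(q,x),\psi(q,x))=
\begin{cases}
(q,\;z_{j,t_a(b)}) & \mbox{if } j=i+1,\\
(z_{i,t_b^{-1}(a)},\;x) & \mbox{if } j=i-1,\\
(q,\;x) & \mbox{otherwise.}
\end{cases}
$$
The map $(\phi,\psi)$ preserves each set $Z_i\times Z_j$.  On such a set it
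keeps one coordinate and permutes the other.  Hence $W^{(r)}$ is
bi-reversible.

\begin{lemma}\label{series1}
The group $G(W^{(r)})$ is finite.
\end{lemma}

\begin{proof}
The states of $W^{(2)}$ act on words letter by letter, so $G(W^{(2)})\cong
T$.  If $r+1$ is odd, then $W^{(r+1)}$ is obtained from $W^{(r)}$ by adding
five states that act trivially on words.  So the two automata define the
same group.  If $r+1$ is even, the same is true of their duals.  The lemma
follows by induction from Lemma \ref{auto1}.
\end{proof}

Fix $r$.  The defining relations of $\Gamma(W^{(r)})$ say that
$$
z_{i,a}\,z_{i+1,b}\,z_{i,a}^{-1}=z_{i+1,t_a(b)},\qquad 1\le i<r,
$$
and that $Z_i$ commutes with $Z_j$ elementwise whenever $|i-j|$ is odd and
greater than $1$.  For $1\le i\le r$ let $F_i$ be the subgroup generated by
$Z_i\cup Z_{i-2}\cup Z_{i-4}\cup\dots$, and let $F_0=1$.  By Proposition
\ref{auto2}, $F_i$ is free on these generators.  Define a homomorphism
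$h_i:F_i\to T$ by sending each $z_{i,a}$ to $t_a$ and the other generators
to $1$.  Then
\begin{equation}\label{eq5}
g\,z_{i+1,b}\,g^{-1}=z_{i+1,h_i(g)(b)},\qquad g\in F_i,\ i<r.
\end{equation}

The set $F_iF_{i-1}$ is a subgroup, since for $i\ge2$ it is the image of
$\Gamma(W^{(i)})$.  Let $K_i$ be the core of $F_i$ in this subgroup.  By
(\ref{eq5}), conjugation by $F_{i-1}$ preserves $Z_i$.  So all conjugates of
$Z_i$ in $F_iF_{i-1}$ lie in $F_i$, that is, $Z_i\subset K_i$.  It follows
that for each $w\in F_{i-1}$ the formula $h_{i,w}(k)=h_i(w^{-1}kw)$ defines
an epimorphism $h_{i,w}:K_i\to T$.  For $i<r$, $k\in K_i$, and $w\in
F_{i-1}$, formula (\ref{eq5}) gives
\begin{equation}\label{eq6}
k\,w\,z_{i+1,b}=w\,z_{i+1,\sigma(b)}\,(w^{-1}kw),\qquad
\mbox{where }\sigma=h_{i,w}(k).
\end{equation}

We shall use the standard fact that $\nu$ epimorphisms from a group onto a
non-Abelian simple group $T$, with pairwise distinct kernels, combine into
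an epimorphism onto $T^\nu$.

\begin{lemma}\label{series2}
For $1\le i\le r$, the epimorphisms $h_{i,w}$, $w\in F_{i-1}$, have at least
$\exp_{i-1}(1)$ distinct kernels.
\end{lemma}

\begin{proof}
The case $i=1$ is trivial.  For $i=2$ take $w=z_{1,1}^{-1}$.  Then
$h_{2,1}(z_{2,1})=t_1$ and $h_{2,w}(z_{2,1})=t_2$ have different orders, so
the two kernels differ.

Suppose that for some $i$, $2\le i<r$, there are at least $\nu\ge2$ distinct
kernels.  Then the tuple $(h_{i,w}(k))_{w\in F_{i-1}}$ takes at least
$60^\nu$ values as $k$ runs over $K_i$.  The element $wz_{i+1,b}w^{-1}$
belongs to $K_{i+1}$, and $h_{i+1}(w)=1$.  So (\ref{eq6}) implies that
$$
h_{i+1,k^{-1}}(wz_{i+1,b}w^{-1})=t_{\sigma(b)},\qquad
\mbox{where }\sigma=h_{i,w}(k).
$$
Since $t_1,\dots,t_5$ are distinct, the epimorphism $h_{i+1,k^{-1}}$
determines the tuple.  We thus obtain at least $60^\nu$ distinct
epimorphisms.  At most $|\Aut(T)|=120$ of them share a kernel, and
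$60^\nu/120\ge2^\nu$.
\end{proof}

\begin{theorem}\label{series3}
For any $n\ge1$ the automaton $W^{(2n)}$, which has $5n$ states and $5n$
letters, defines a finite group of order at least $\exp_{2n-1}(1)$.
\end{theorem}

\begin{proof}
The group is finite by Lemma \ref{series1}.  Let $r=2n$ and $i=r-1$, so that
$F_Q=F_i$ and $F_X=F_{i+1}\ge F_{i-1}$.  By (\ref{eq6}), an element $k\in
K_i$ sends the coset $wz_{r,b}F_Q$ to $wz_{r,\sigma(b)}F_Q$, where
$\sigma=h_{i,w}(k)$.  Distinct elements of $F_X$ lie in distinct cosets of
$F_Q$.  So the image of $k$ in $F_Q/K_Q\cong G(W^{(r)})$ determines
$h_{i,w}(k)$ for all $w\in F_{i-1}$.  By Lemma \ref{series2}, this image
takes at least $60^\nu\ge2^\nu$ values, where $\nu=\exp_{2n-2}(1)$.
\end{proof}

In geometric terms, the presentation complex of $\Gamma(W^{(2n)})$ consists
of $25n^2$ squares and is finitely covered by a product of two graphs, but
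every such cover has degree at least $\exp_{2n-1}(1)$.  So the bound in
Theorem \ref{main4} cannot be replaced by an elementary function either.

\end{document}
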